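# The Wulff construction for $\phi^4_3$ up to the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a surface order large deviation principle for the continuum $\phi^4_3$ measure on large tori, whenever its spontaneous magnetisation is positive. The rate function is the perimeter multiplied by a positive, isotropic surface tension. This replaces the low temperature upper bound of Chandra, Gunaratnam and Weber by an exact limit, valid in the whole two-phase region. At low temperature we show that the surface tension is of order $\beta$, where their bound gives $\sqrt\beta$. We also show that the spontaneous magnetisation is continuous, and bound the spectral gap of the dynamical model.

## 1 Introduction

Let $\mathbb T_N=(\mathbb R/N\mathbb Z)^3$, $N\in\mathbb N$. For $\lambda>0$ and $r\in\mathbb R$, let $\nu_N$ be the $\phi^4_3$ measure, formally
$$d\nu_N(\phi)\propto\exp\Big(-\int_{\mathbb T_N}\tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac r2\phi^2\,dx\Big)\prod_x d\phi(x).$$
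The renormalisation is fixed in Section 2. Our subject is the cost of forcing the magnetisation $\mathfrak m_N=N^{-3}\int\phi$ away from its equilibrium values $\pm m_*$. These are defined by
$$P(r,h)=\lim_{N\to\infty}\frac1{N^3}\log\int e^{hN^3\mathfrak m_N}d\nu_N,\qquad m(r,h)=\partial_hP(r,h),\qquad m_*=\lim_{h\downarrow0}m(r,h).\tag{1.1}$$

Phase coexistence was established by Glimm, Jaffe and Spencer [GJS75] in 2D and by Fröhlich, Simon and Spencer [FSS76] in 3D. Chandra, Gunaratnam and Weber [CGW22] studied the measure $\nu_{\beta,N}$ with potential $\beta^{-1}(\phi^2-\beta)^2$, which corresponds to $\lambda=4/\beta$ and $r=r_\beta=-4+O(1/\beta)$. For $\zeta\in(0,1)$, $\beta>\beta_0(\zeta)$ and large dyadic $N$, they proved
$$N^{-2}\log\nu_{\beta,N}\big(|\mathfrak m_N|<\zeta\sqrt\beta\big)\le-C(\zeta)\sqrt\beta.\tag{1.2}$$
We know of no stronger result for the continuum model.

Much more is known on the lattice. For the Ising model the exact rate is given by the Wulff construction, due to Dobrushin, Kotecký and Shlosman [DKS92] in 2D, and to Bodineau [B99] and Cerf and Pisztora [CP00] in higher dimensions. It holds at all subcritical temperatures by [P96, B05, B06]. For lattice $\phi^4$, Gunaratnam, Panagiotis, Panis and Severo [GPPS25] proved surface order bounds up to the critical point; see also [GKPPS26]. These results concern a fixed lattice spacing.

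Write $\mathbb T=\mathbb T_1$ and $\phi^N=\phi(N\,\cdot)$. For $E\subset\mathbb T$, let $u_E=m_*(\mathbf 1_E-\mathbf 1_{E^c})$ and let $\operatorname{Per}(E)$ be the perimeter of $E$. The isoperimetric profile $I(v)=\min\{\operatorname{Per}(E):|E|=v\}$ is continuous and positive on $(0,1)$, and $I\le I(1/2)=2$ [H72].

**Theorem 1.1.** *Let $\lambda>0$ and $r\in\mathbb R$ be such that $m_*>0$. There exists $\tau=\tau(\lambda,r)\in(0,\infty)$ such that, under $\nu_N$, the fields $\phi^N$ satisfy a large deviation principle in $H^{-2}(\mathbb T)$ with speed $N^2$ and good rate function*
$$\mathcal I(u)=\begin{cases}\tau\operatorname{Per}(E)&\text{if }u=u_E,\\ \infty&\text{otherwise.}\end{cases}$$
*In particular, for every $\zeta\in(0,1)$,*
$$\lim_{N\to\infty}\frac1{N^2}\log\nu_N\big(|\mathfrak m_N|<\zeta m_*\big)=-\tau\min_{|2v-1|\le\zeta}I(v).\tag{1.3}$$

*Proof.* See Section 3.4. ∎

The theorem also holds for $\nu_{\beta,N}$ (Remark 2.2). The next result shows that the correct order in (1.2) is $\beta$.

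**Theorem 1.2.** *Let $\lambda=4/\beta$ and $r=r_\beta$. There exist $c,C>0$ such that, for all large $\beta$,*
$$|m_*-\sqrt\beta|\le C,\qquad c\beta\le\tau\le C\beta.$$

*Proof.* See Section 7. ∎

We expect $\tau/\beta$ to converge to the classical value $4\sqrt2/3$, but do not prove this. Our limits in $N$ are taken at fixed $\beta$.

The proof also gives a continuum analogue of the continuity theorems of [ADS15, GPPS22]. It shows that Theorem 1.1 covers exactly an open half-line $r<r_c(\lambda)$.

**Corollary 1.3.** *For every $\lambda>0$, the function $r\mapsto m_*$ is continuous.*

*Proof.* See Section 5.3. ∎

The main obstacle is that finite energy arguments, on which the lattice theory relies, degenerate as the spacing tends to zero. We replace them by three arguments that are uniform in the spacing.

- A Dirichlet wall can be built by raising the mass in nested layers, at bounded cost per unit area.
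- Large Dirichlet boxes have long-range order of size $m_*$. This follows from the Lee–Yang theorem and a continuum version of an argument of Lebowitz [L77].
- In 3D, Gaussian domination makes a change of phase on scale $L$ cost at least $cL$. This turns long-range order into contour bounds without slab percolation.

The geometric part of the proof follows the scheme of [B99, BIV00, CP00], with external fields in place of boundary conditions.

### 1.1 Application to the dynamics

Let $\mathrm{gap}_{\beta,N}$ be the spectral gap of the dynamical $\phi^4_3$ model with invariant measure $\nu_{\beta,N}$. The bound (1.2) was used in [CGW22] to show that it is at most $e^{-C\sqrt\beta N^2}$ for large $\beta$.

**Corollary 1.4.** *For every $\beta$ with $m_*>0$, we have $\limsup_{N\to\infty}N^{-2}\log\mathrm{gap}_{\beta,N}\le-2\tau$.*

*Proof.* See Section 8. ∎

### 1.2 Paper organisation

Section 2 defines the model and lists the results that we quote. Section 3 proves Theorem 1.1 conditionally on a moment estimate (Proposition 3.2) and on two bounds involving $\tau$ (Proposition 3.6). Section 4 develops the tools for both propositions, which are proved in Sections 5 and 6. Sections 7 and 8 treat low temperatures and the spectral gap.

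## 2 The model

### 2.1 Lattice approximation

We work on $(\varepsilon\mathbb Z/N\mathbb Z)^3$ with $\varepsilon=2^{-j}$. There, sets stand for the lattice points they contain, $\int$ means $\varepsilon^3\sum$, and $\phi(f)=\int f\phi$. Derivatives with respect to $f(x)$ are normalised accordingly.

Let $G_\varepsilon$ be the Green function of $1-\Delta$ on $\varepsilon\mathbb Z^3$, and set $a_\varepsilon=-3\lambda G_\varepsilon(0)+6\lambda^2\int G_\varepsilon^3$. Given a domain $U$, an additional mass $V\ge0$ and a field $f$, let $\langle\cdot\rangle^U_{V,f}$ be the expectation for the density proportional to
$$\exp\Big(-\int\tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac12(r+a_\varepsilon+V)\phi^2-f\phi\Big),\qquad\phi=0\text{ outside }U.$$
We omit $U=\mathbb T_N$, and omit $V$ or $f$ when they vanish or are fixed.

The closed $R$-neighbourhood of a set $\Sigma$ is $[\Sigma]_R$, and the average of $\phi$ over a box $b$ is $X_b$. Lattice estimates are asserted for $\varepsilon$ small enough, depending on $N$ and on the sets involved. Constants never depend on $N$ or $\varepsilon$.

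### 2.2 Correlation inequalities

By Griffiths' inequalities, correlations in a field $f\ge0$ are non-negative, increasing in $f$ and $U$, and decreasing in $V$. If $|f'|\le f$, the inequalities of Ginibre and Lebowitz [G70, L74, EM75] give
$$|\langle\phi_x\rangle_{f'}|\le\langle\phi_x\rangle_f,\qquad\langle\phi_x^2\rangle_{f'}\le\langle\phi_x^2\rangle_f,\qquad\langle\phi_x;\phi_y\rangle_f\le\langle\phi_x;\phi_y\rangle_{f'}.\tag{2.1}$$

We recall why the last one allows a signed $f'$. Take independent copies $\phi^1,\phi^2$ with field $f$ and $\phi^3,\phi^4$ with field $f'$. Define $\xi^1,\dots,\xi^4$ by
$$2\xi^{1,2}=(\phi^1+\phi^2)\pm(\phi^3+\phi^4),\qquad2\xi^{3,4}=(\phi^3-\phi^4)\pm(\phi^1-\phi^2).$$
Then $\sum_i(\phi^i)^4$ equals $-6\xi^1\xi^2\xi^3\xi^4$ plus a function that is even in each $\xi^i$. The fields acting on the $\xi^i$ are $f+f'$, $f-f'$, $0$, $0$. So all monomials in the $\xi^i$ have non-negative mean. The mean of $\xi^3_x\xi^4_y+\xi^4_x\xi^3_y$ is the difference of the two covariances.

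In particular, (2.1) contains the GHS inequality. Thus the magnetisation is concave in non-negative directions and, for $f,g\ge0$,
$$\langle\phi_x;\phi_y^2\rangle_f\le2\langle\phi_y\rangle_f\langle\phi_x;\phi_y\rangle_f,\qquad\langle\phi_x\rangle_{f+g}\le\langle\phi_x\rangle_f+\langle\phi_x\phi(g)\rangle_0.\tag{2.2}$$

The lattice field is a limit of block spins of Ising ferromagnets, with convergence of exponential moments [SG73]. It therefore satisfies the Lee–Yang theorem. It also satisfies the Gaussian inequality [N75]: even correlations are bounded by the Wick sum built from $\langle\phi_x\phi_y\rangle$. A ghost spin extends this to $f\ge0$.

On the torus, with constant mass and no field, Gaussian domination [FSS76] states that $\log\langle e^{\phi(g)}\rangle\le\frac12(g,(-\Delta)^{-1}g)$ if $\int g=0$. Let $\Pi$ be an orthogonal projection that annihilates constants, and suppose $0\le T=\theta\Pi(-\Delta)^{-1}\Pi\le\frac12$. Averaging over a Gaussian $g$ gives
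$$\log\big\langle e^{\frac\theta2\|\Pi\phi\|_2^2}\big\rangle\le-\tfrac12\log\det(1-T)\le\tfrac12(\operatorname{tr}T+\operatorname{tr}T^2).\tag{2.3}$$

### 2.3 Inputs from the construction of $\phi^4_3$

**(I1)** The lattice measures converge weakly to $\nu_N$ as $\varepsilon\to0$; see [HM18, GH21] and [CGW22, Section 6.4]. By the Gaussian inequality, the exponential moments of $\phi(f)$ also converge, for bounded piecewise continuous $f$.

**(I2)** For large $\beta$ and $N\in4\mathbb N$, with the sum over the unit cubes of $\mathbb T_N$ and $C$ independent of $\beta$,
$$\int\exp\Big(4\sum_Q\big||X_Q|-\sqrt\beta\big|\Big)d\nu_{\beta,N}\le e^{CN^3}.\tag{2.4}$$
This follows from [CGW22, Proposition 3.6], since $||X_Q|-\sqrt\beta|\le|X_Q^2-\beta|/\sqrt\beta\le|Q_1|+|Q_2|$ in the notation there.

**(I3)** Let $S_M(x)=\langle\phi_0\phi_x\rangle_{M,0}$ and $\chi(M)=\int S_M$. There exist $M_1,C_1$ such that
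$$\int_{M_1}^\infty\big(\chi(M)-M^{-1}\big)_+dM\le C_1.$$
They can be chosen uniformly for small $\lambda$ and bounded $r$ [BD24, Propositions 4.1 and 4.2]. Moreover, for small $\lambda$ and a mass $r'=1+O(e^{-cN})$, the two-point function differs from the Green function of $1-\Delta$ by a uniformly bounded amount in $L^1\cap L^\infty$; see [BFS83] and [BD24, Section 4].

**(I4)** For arbitrarily large $M_0$, the measures $\nu_N$ at mass $r+M_0$ converge as $N\to\infty$ to a Euclidean invariant, reflection positive, non-degenerate measure $\mu$. After a dilation, this is the small coupling theorem of [DHYZ25].

**(I5)** The lattice field can be written as $\phi=Z-\lambda Y+\Upsilon$ [GH21, Sections 4 and 6]. Here $Z$ is the stationary free field, $Y=(\partial_t-\Delta+1)^{-1}{:}Z^3{:}$, and $\Upsilon$ is tight in $H^{3/4}_{\rm loc}$ uniformly in $N,\varepsilon$.

We use (I5) only as follows. Let $w\in C_c^\infty$ and let $\varrho_\kappa$ be a radial mollifier. Up to a deterministic constant, $\int w(\phi^2-(\varrho_\kappa*\phi)^2)$ tends to zero in probability as $\varepsilon\to0$ and then $\kappa\to0$, uniformly in $N$. Indeed, on expanding the square, ${:}Z^2{:}$ and $ZY$ are the standard Gaussian objects, and the other products are continuous in the Besov norms of their factors.

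### 2.4 First consequences

Dilation by $2^j$ maps $(\lambda,r,N)$ to $(2^{-j}\lambda,r_j,2^jN)$, where $r_j\to0$. So (2.4) and monotonicity in the mass give $\int e^{2\phi(1)}d\nu_N\le e^{CN^3}$ for all $\lambda,r,N$, with $C=C(\lambda,r)$. By convexity, the magnetisation in field $1$ is bounded. By (2.1) and concavity, there is then $A\ge1$ with
$$|\langle\phi_x\rangle^U_{V,f}|\le AH\qquad\text{whenever }|f|\le H,\ H\ge1.\tag{2.5}$$

For $0\le f\le1$, (2.1) gives $\langle\phi_x\phi_y\rangle^U_{V,f}\le S_0(x-y)+A^2$. The average of $S_0$ is bounded, and $\hat S_0(k)\le C|k|^{-2}$ by Gaussian domination. Separating $|k|\le1$ from $|k|>1$, we get, for any unit cubes $Q,Q'$,
$$\int_Q\int_{Q'}\big(\langle\phi_x\phi_y\rangle^U_{V,f}\big)^2\le C.\tag{2.6}$$

Let $W=\frac12\int w\phi^2$ and $\rho=e^{-W}/\langle e^{-W}\rangle$, and let $\operatorname{Var}_s$ refer to the measure tilted by $e^{-sW}$. The Gaussian inequality and Taylor's formula give, for $q\ge1$,
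$$\operatorname{Var}(W)\le\tfrac12\iint|w(x)w(y)|\langle\phi_x\phi_y\rangle^2,\qquad\log\langle\rho^q\rangle\le\tfrac{q^2}2\sup_{0\le s\le q}\operatorname{Var}_s(W).\tag{2.7}$$
As (2.6) is available for every $r$, a bounded local change of mass has a density that is bounded in every $L^q$.

**Proposition 2.1.** *The limit $P$ in (1.1) exists. The function $m(r,\cdot)$ extends analytically to $\{\operatorname{Re}h>0\}$, with non-negative real part. For $h>0$, let $\varepsilon\to0$ first. Then $\langle\phi_0\rangle_{0,h}\to m(r,h)$ as $N\to\infty$, and $\langle X_D\rangle^D_{0,h}\to m(r,h)$ as the sides of an axis-parallel box $D$ tend to infinity.*

*Proof.* See Section 4.3. ∎

**Remark 2.2.** The counterterms of [CGW22] are computed on $\mathbb T_N$, so $\nu_{\beta,N}$ has mass $r_\beta+O(e^{-cN})$. By (2.6) and (2.7), the densities of $\nu_{\beta,N}$ and $\nu_N$ with respect to each other have $L^q$ norms tending to $1$, for each $q<\infty$. By Hölder's inequality, the two sequences obey the same large deviation principle.

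## 3 Surface order large deviations

Throughout this section $m_*>0$. Events are called *negligible* if their probabilities $p_N$ satisfy $N^{-2}\log p_N\to-\infty$.

### 3.1 Block averages and contour bounds

Given large integers $\ell,k$, put $n=\lfloor N/(k\ell)\rfloor$ and $L=N/n$. Divide $\mathbb T_N$ into $n^3$ *cubes* of side $L$, and divide each cube into $k^3$ *blocks*. The side of a block lies in $[\ell,2\ell]$.

A *domino* is the union of two cubes $Q,Q'$ that share a face. It is *$\eta$-good* if $|X_Q-\sigma m_*|\le\eta$ and $|X_{Q'}-\sigma m_*|\le\eta$ for a common sign $\sigma$. Otherwise it is *$\eta$-bad*.

**Proposition 3.1.** *For all $\eta,p>0$ there exist $\ell,k$ such that, for large $N$ and every set $\Gamma$ of dominoes,*
$$\nu_N(\text{every domino of }\Gamma\text{ is }\eta\text{-bad})\le p^{|\Gamma|}.$$

*Proof.* See Section 3.2. ∎

The main input is the following estimate, which does not require $m_*>0$.

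**Proposition 3.2.** *For every $\eta>0$, all $\ell\ge\ell_0(\eta)$ and all $k\ge k_0(\ell,\eta)$, every domino $D$ satisfies*
$$\limsup_{\varepsilon\to0}\ \operatorname*{avg}_{b\subset D}\big\langle(X_b^2-m_*^2)^2\big\rangle^D\le\eta,$$
*where the average is over the blocks of $D$.*

*Proof.* See Section 5.3. ∎

Averages exceeding $m_*$ have a cost of volume order.

**Lemma 3.3.** *For $\eta>0$ there is $h>0$ such that, for large $N$, any disjoint cubes $b_1,\dots,b_j$ of common side $s$, and any $t\ge\eta$,*
$$\mathbb P\Big(\sum_i(|X_{b_i}|-m_*)_+\ge tj\Big)\le\big(3e^{-hts^3/2}\big)^j.$$
*This holds on the lattice and under $\nu_N$.*

*Proof.* Choose $h$ with $m(r,h)<m_*+\eta/2$. The sum is the maximum of $\sum_i(e_iX_{b_i}-|e_i|m_*)$ over $e\in\{0,\pm1\}^j$. By (2.1), $\log\langle e^{\phi(f)}\rangle\le\langle\phi_0\rangle_{0,h}\|f\|_1$ whenever $|f|\le h$. Apply Markov's inequality with $f=h\sum_ie_i\mathbf 1_{b_i}$ and sum over $e$. ∎

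### 3.2 Proof of Proposition 3.1 assuming Proposition 3.2

We prove the statement with $10\eta$ in place of $\eta$, and may assume $10\eta<m_*$. Call a block *off* if $||X_b|-m_*|>7\eta$. Say that a domino $D$ has

- *type I* if $\operatorname{avg}_{b\subset D}(X_b-X_D)^2>\eta^2$;
- *type II* if more than half of its blocks are off.

Suppose $D$ has neither type. By Chebyshev's inequality, some block that is not off satisfies $|X_b-X_D|\le2\eta$. Hence $||X_D|-m_*|\le9\eta$. Also $|X_Q-X_D|=|X_{Q'}-X_D|\le\eta$ by Jensen's inequality. So $D$ is $10\eta$-good.

Any $\Gamma$ contains at least $|\Gamma|/11$ disjoint dominoes. By a union bound, it suffices to show that $j$ given disjoint dominoes all have a given type with probability at most $p_1^j$, where $p_1$ can be made arbitrarily small.

**Type I.** Let $\Pi$ project onto functions that are supported on the $j$ dominoes, are constant on blocks, and have mean zero on each domino. The Poincaré inequality on a domino gives $\|\Pi(-\Delta)^{-1}\Pi\|\le CL^2$. The normalised indicator of each block contributes at most $C\ell^2$ to the trace, so
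$$\operatorname{tr}\Pi(-\Delta)^{-1}\Pi\le Cjk^3\ell^2\le CjL^3/\ell.$$
If all the dominoes have type I, then $\|\Pi\phi\|_2^2\ge2jL^3\eta^2$. By (2.3) with $\theta=c/L^2$, this has probability at most $\exp(-cjL(\eta^2-C/\ell))$. That suffices for large $\ell$.

**Type II.** We use the Ising approximants of [SG73] and pass to the limit at the end. This is legitimate because the event is open. For sufficiently accurate approximants, Proposition 3.2 holds with twice the error, and Lemma 3.3 holds with $4$ in place of $3$.

In the Edwards–Sokal coupling [Gr06], $X_b=\sum_{\mathcal C}w_{\mathcal C}\sigma_{\mathcal C}$. The sum is over FK clusters, $w_{\mathcal C}\ge0$ is the weight of $\mathcal C$ in $b$, and the signs are independent and uniform. The variable $Y_b=\max_{\mathcal C}w_{\mathcal C}$ is increasing in the FK configuration. Call $b$ *heavy* if $Y_b\ge m_*-\eta$. In a domino of type II, either a quarter of the blocks are not heavy, or a quarter are both heavy and off. We treat these cases separately.

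*First case.* Put $s_i=\sum_{\mathcal C}w_{\mathcal C}^i$. Given the clusters, $X_b^2$ has mean $s_2$ and variance $2(s_2^2-s_4)\ge2(s_2-Y_b^2)^2$. Therefore, in the free FK measure of $D$,
$$\mathbb E(Y_b^2-m_*^2)^2\le2\big\langle(X_b^2-m_*^2)^2\big\rangle^D.$$
By Proposition 3.2 and Markov's inequality, the first case has arbitrarily small probability in that measure. It is a decreasing event, and the FK measure of the torus dominates the product of the free measures of disjoint dominoes. This gives the bound $p_1^j$.

*Second case.* Fix a set $\mathcal A$ of blocks, and suppose that they are all heavy and off. Choose a heaviest cluster $\mathcal C_b$ in each, and write $X_b=\sigma_{\mathcal C_b}Y_b+R_b$. If $|X_b|<m_*-7\eta$, then $|R_b|\ge6\eta$. If $|X_b|>m_*+7\eta$, then $Y_b+|R_b|\ge m_*+7\eta$. Either way,
$$Y_b+|R_b|/3\ge m_*+\eta.$$

Choose $\theta\in\{\frac14,\frac12\}$ uniformly, and flip each of the distinct clusters $\mathcal C_b$ independently with probability $\theta$. Primes denote the new values. The mean $\bar R_b(\theta)$ of $R_b'$ is affine in $\theta$, so $R_b=2\bar R_b(\frac14)-\bar R_b(\frac12)$. Hence $|\bar R_b(\theta)|\ge|R_b|/3$ for one of the two values of $\theta$.

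Given $\theta$, the new sign of $\mathcal C_b$ is independent of $R_b'$, and it takes each value with probability at least $\frac14$. Jensen's inequality now gives $\mathbb E(|X_b'|-m_*)_+\ge\eta/8$. So some flip achieves
$$\sum_{b\in\mathcal A}(|X_b'|-m_*)_+\ge\eta|\mathcal A|/8.$$
Given the clusters, there are at most $2^{|\mathcal A|}$ flips, and each preserves the law of the signs. By Lemma 3.3, the blocks of $\mathcal A$ are all heavy and off with probability at most $(8e^{-h\eta\ell^3/16})^{|\mathcal A|}$.

There are at most $2^{2jk^3}$ choices of $\mathcal A$, each with $|\mathcal A|\ge jk^3/2$. For large $\ell$ we again obtain $p_1^j$. ∎

### 3.3 Removing small contours

The next lemma is a local version of the tightness argument of [BIV00].

**Lemma 3.4.** *Let $\eta>0$ and $p\le p_0(\eta)$. Let $\sigma:\mathbb T\to\{\pm1\}$ be random and constant on the cells of the grid of mesh $1/n$. Suppose that any $j$ given faces all separate opposite signs with probability at most $p^j$. Then there is a set $E=E(\sigma)$ such that, for each fixed cube $\Delta\subset\mathbb T$, large $n$ and all $t>0$,*
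$$\mathbb P(\operatorname{Per}(E)>t)\le2p^{tn^2/2},\qquad\mathbb P\big(|\Delta\cap(E\,\triangle\,\{\sigma=1\})|>\eta|\Delta|\big)\le e^{-\eta|\Delta|n^{11/4}/2}.$$

*Proof.* Contours are the connected components of the union of the closed faces that separate opposite signs. At most $C^j$ possible contours of size $j$ contain a given face. Expanding the product shows that, for $z_\gamma\ge0$,
$$\mathbb E\prod_{\gamma\text{ present}}(1+z_\gamma)\le\exp\sum_\gamma z_\gamma p^{|\gamma|}.\tag{3.1}$$

Call $\gamma$ small if $|\gamma|\le\sqrt n$. A small contour lifts to a mod 2 cycle in $\mathbb R^3$, which bounds at most $|\gamma|^{3/2}$ cells. Flip the interior of each small contour, and let $E$ be the resulting plus set. Its boundary is the union of the large contours.

For the first bound, take $z_\gamma=p^{-|\gamma|/2}$ on large contours and zero otherwise. The right side of (3.1) is then at most $2$.

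For the second, let $\theta=n^{-1/4}$. For small contours whose interior meets $\Delta$, take $z_\gamma=e^{\theta|\gamma|^{3/2}}-1\le\theta|\gamma|^{3/2}e^{|\gamma|}$. The right side of (3.1) is then at most $\exp(Cp\theta|\Delta|n^3)$. In both cases Markov's inequality finishes the proof. ∎

For bounded piecewise continuous $\psi$ on $\mathbb T$, set $\Lambda_N(\psi)=N^{-2}\log\int e^{N^2\phi^N(\psi)}d\nu_N$. This corresponds to the field $N^{-1}\psi(\cdot/N)$. By (2.5),
$$|\Lambda_N(\psi)-\Lambda_N(\psi')|\le A\|\psi-\psi'\|_1\qquad\text{if }|\psi|,|\psi'|\le N.\tag{3.2}$$

**Proposition 3.5.** *Every subsequence of $(\phi^N)$ has a further subsequence that satisfies a large deviation principle in $H^{-2}(\mathbb T)$ with speed $N^2$ and some good rate function $\mathcal J$. If $\mathcal J(u)<\infty$, then $u=u_F$ with $\operatorname{Per}(F)\le C\mathcal J(u)$. Moreover, $\mathcal J(\pm m_*)=0$.*

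*Proof.* If $|\psi|\le1$, then (2.5) gives $\mathbb Ee^{\theta N^3\phi^N(\psi)}\le e^{AN^3(1+2\theta^2)}$ for all real $\theta$. Averaging over a Gaussian $\theta$ yields $\mathbb Ee^{cN^3\phi^N(\psi)^2}\le2e^{AN^3}$. Apply this to the Fourier modes, and use Jensen's inequality with weights proportional to $(1+|k|^2)^{-7/4}$. It follows that $\phi^N$ lies in a fixed ball of $H^{-7/4}$ outside a negligible event. This is exponential tightness in $H^{-2}$, and the first claim follows from [DZ98, Lemma 4.1.23].

Take $\eta<m_*$ and then $p$ small. Apply Proposition 3.1, and apply Lemma 3.4 to $\sigma_Q=\operatorname{sgn}X_Q$. This produces random sets $E_N$. Let $\bar\phi$ equal $X_Q$ on $Q/N$. With $D_Q$ the domino formed by $Q$ and its neighbour in direction $e_1$,
$$|X_Q-m_*\sigma_Q|\le\eta+(|X_Q|-m_*)_++m_*\mathbf 1_{D_Q\text{ is }\eta\text{-bad}}.$$
Among $j$ given dominoes, more than $\eta j$ are bad with probability at most $(2p^\eta)^j$. Together with Lemmas 3.3 and 3.4, this shows that for each fixed cube $\Delta$, outside a negligible event,
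$$\int_\Delta|\bar\phi-u_{E_N}|\le\tfrac\delta2|\Delta|,\qquad\delta=8(1+m_*)\eta.$$

For smooth $\psi$, let $\bar\psi$ be obtained by averaging over the cells $Q/N$. Then $\phi^N(\psi)-\int\psi\bar\phi=\phi^N(\psi-\bar\psi)$. By (3.2), any fixed deviation of this quantity from zero is negligible. Dividing $\mathbb T$ into cubes on which $\psi$ is almost constant, we conclude that, outside a negligible event,
$$\Big|\phi^N(\psi)-\int\psi u_{E_N}\Big|\le\delta\|\psi\|_1.\tag{3.3}$$
In addition, $\nu_N(\operatorname{Per}(E_N)>t)\le2e^{-c_\delta tN^2}$ for some $c_\delta>0$.

Suppose $\mathcal J(u)<c_\delta t$. By the large deviation lower bound, there are configurations arbitrarily close to $u$ that satisfy $\operatorname{Per}(E_N)\le t$, and (3.3) for any given finite list of $\psi$. Sets of perimeter at most $t$ form a compact subset of $L^1$. Hence there is $F$ with $\operatorname{Per}(F)\le t$ and $|(u-u_F)(\psi)|\le\delta\|\psi\|_1$ for all smooth $\psi$. That is, $\|u-u_F\|_\infty\le\delta$.

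For $\delta<m_*$ this forces $F=\{u>0\}$. Letting $\delta\to0$ gives $u=u_F$, and one fixed $\delta<m_*$ gives $\operatorname{Per}(F)\le\mathcal J(u)/c_\delta$.

Finally, $\mathcal J$ has a zero, which must be $m_*$ or $-m_*$. By symmetry both are zeros. ∎

### 3.4 Proof of the main result

For $\psi^\pm\ge0$, define
$$\Theta_N(\psi^+,\psi^-)=\Lambda_N(\psi^++\psi^-)-\Lambda_N(\psi^+-\psi^-).$$
An *oriented cube* $\Delta$ is a closed cube in any position, divided into halves $\Delta^\pm$ by a plane parallel to a face.

**Proposition 3.6.** *There exists $\tau\in[0,\infty)$ with the following properties.*

*(a) For each $\tau'<\tau$ there is $K$ such that, for any finite family of disjoint oriented cubes $\Delta_i\subset\mathbb T$ with sides $\rho_i<\frac12$, the functions $\psi^\pm=\sum_iK\rho_i^{-1}\mathbf 1_{\Delta_i^\pm}$ satisfy*
$$\liminf_N\Theta_N(\psi^+,\psi^-)\ge\tau'\sum_i\rho_i^2.$$

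*(b) For every polyhedral $E\subset\mathbb T$ and every $K'>0$,*
$$\limsup_N\Theta_N(K'\mathbf 1_E,K'\mathbf 1_{E^c})\le\tau\operatorname{Per}(E).$$

*Proof.* See Section 6. ∎

*Proof of Theorem 1.1.* It suffices to identify every $\mathcal J$ given by Proposition 3.5. Along the corresponding subsequence, Varadhan's lemma gives
$$\Lambda_N(\psi)\to\sup_F\Big\{\int\psi u_F-\mathcal J(u_F)\Big\}$$
for smooth $\psi$. By (3.2), this extends to piecewise continuous $\psi$. If $\psi\ge0$, the limit is $m_*\int\psi$. Hence
$$\Theta_N(\psi^+,\psi^-)\to\inf_F\Big\{\mathcal J(u_F)+2m_*\int_{F^c}\psi^++2m_*\int_F\psi^-\Big\}.\tag{3.4}$$

Let $E$ have finite perimeter, and let $\delta>0$. De Giorgi's structure theorem and Vitali's covering theorem [M12, CP00] provide finitely many small disjoint oriented cubes with
$$\Big|\sum_i\rho_i^2-\operatorname{Per}(E)\Big|\le\delta,\qquad|\Delta_i^+\setminus E|+|\Delta_i^-\cap E|\le\delta\rho_i^3.$$
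Taking $F=E$ in (3.4) and using (a), we get $\mathcal J(u_E)\ge(\tau'-2m_*K\delta)\sum_i\rho_i^2$. Let $\delta\to0$ and then $\tau'\to\tau$. This gives $\mathcal J(u_E)\ge\tau\operatorname{Per}(E)$.

For polyhedral $E$, (b) and (3.4) give
$$\inf_F\{\mathcal J(u_F)+2m_*K'|E\,\triangle\,F|\}\le\tau\operatorname{Per}(E).$$
Letting $K'\to\infty$, lower semicontinuity yields $\mathcal J(u_E)\le\tau\operatorname{Per}(E)$. Every set of finite perimeter is an $L^1$ limit of polyhedral sets with converging perimeters, so this bound holds in general.

Thus $\mathcal J(u_E)=\tau\operatorname{Per}(E)$, and Proposition 3.5 shows that $\tau>0$ and $\mathcal J=\mathcal I$. Finally, (1.3) follows from the contraction principle and the continuity of $I$. ∎

## 4 The interface free energy

### 4.1 Trading mass for field

For $f,g\ge0$, define
$$\mathcal T^U_V(f,g)=\log\langle e^{\phi(f+g)}\rangle^U_{V,0}-\log\langle e^{\phi(f-g)}\rangle^U_{V,0}.$$
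This is symmetric in $f$ and $g$, and vanishes if either vanishes on $U$. It is additive over parts of $U$ that are not joined by an edge. Write $u(x)=\langle\phi_x\rangle^U_{V,f+g}$ and $v(x)=\langle\phi_x\rangle^U_{V,f-g}$.

**Lemma 4.1.**

1. *$\mathcal T$ is increasing in $f$, $g$ and $U$, and $0\le-\partial_{V(x)}\mathcal T\le\frac12u(x)^2$.*
2. *$\partial_{f(x)}\mathcal T$ is decreasing in $f$. In particular, $\partial_{f(x)}\mathcal T\le2\langle\phi_x\rangle^U_{V,g}$ and $\int f\,\partial_f\mathcal T\le\mathcal T$.*
3. *Along a path with $\dot V,\dot f,\dot g\ge0$ and $\dot f+\dot g\ge u\dot V$, both $\mathcal T$ and $u$ are non-decreasing.*

*Proof.* We have $\partial_f\mathcal T=u-v$ and $\partial_g\mathcal T=u+v$, which are non-negative by (2.1). Also $-2\partial_{V(x)}\mathcal T=\langle\phi_x^2\rangle_{f+g}-\langle\phi_x^2\rangle_{f-g}$, so (2.1) gives
$$0\le-\partial_V\mathcal T\le\tfrac12(u^2-v^2)\le u\min(u-v,u+v).$$
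Removing a site from $U$ amounts to sending $V$ to infinity there. This proves 1, and 3 for $\mathcal T$. The claim for $u$ is the first inequality of (2.2), used as in [ABF87].

Finally, $\partial_{f(y)}(u-v)(x)\le0$ is the last inequality of (2.1). The two consequences follow by comparison with $f=0$. ∎

### 4.2 Massive regions screen the magnetisation

**Lemma 4.2.** *If $M_0$ is large enough in terms of $M_1$ and $C_1$, then*
$$y(M):=\int(\cosh x_1-1)S_M(x)\,dx\le CM^{-2}\qquad\text{for all }M\ge M_0.$$
*Here $x_1\in[-N/2,N/2]$.*

*Proof.* The Gaussian inequality gives $-\partial_MS_M\le S_M*S_M$. The addition formula for $\cosh$ and the symmetry of $S_M$ then give $-y'\le(\chi+y)^2-\chi^2$. So $z=M^2y$ satisfies
$$-(\log z)'\le2(\chi-M^{-1})+zM^{-2}.$$
At fixed $\varepsilon$ and large $M$, deleting the quartic term increases $S_M$. The resulting Gaussian computation gives
$$\limsup_{M\to\infty}z\le2\varepsilon^{-2}(\cosh\varepsilon-1)\le2.$$
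Put $z_0=2e^{2C_1+1}$ and take $M_0>\max(M_1,z_0)$. If $M\ge M_0$ and $z\le z_0$ on $[M,\infty)$, then (I3) gives $\log z(M)\le\log2+2C_1+z_0/M_0<\log z_0$. By continuity, $z\le z_0$ on $[M_0,\infty)$. ∎

From now on $M_0$ is fixed so that Lemma 4.2 and (I4) both hold.

**Lemma 4.3.** *Let $0\le f\le H$ with $H\ge1$. Suppose that $f=0$ and $V\ge M\ge M_0$ on the ball $B$ of radius $d$ about $x$. Then*
$$\langle\phi_x\rangle^U_{V,f}\le CH\,M^{-1}d^{-2}e^{-d/2}.$$

*Proof.* By monotonicity we may take $U=\mathbb T_N$, $V=M\mathbf 1_B$ and $f=H\mathbf 1_{B^c}$. Raise the mass $s$ on $B^c$ from $0$ to $M$. At the same time, raise the field $H_s$ on $B^c$ according to $\dot H_s=\alpha(s)H_s$, where $\alpha=A$ for $s\le M_0$ and $\alpha=\chi(s)$ for $s>M_0$.

By (2.5) and (2.2), the magnetisation is everywhere at most $\alpha(s)H_s$. By Lemma 4.1(3), it therefore increases along the path. By (I3), $H_M\le CHM$. So (2.2) and Lemma 4.2 give
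$$\langle\phi_x\rangle^U_{V,f}\le CHM\int_{|y|\ge d}S_M(y)\,dy\le\frac{CH}{M(\cosh(d/\sqrt3)-1)},$$
which implies the claim. ∎

### 4.3 Inserting Dirichlet walls

**Proposition 4.4.** *Let $0\le f,g\le H$ with $H\ge1$, and let $\Sigma\subset\mathbb T_N$.*

*(a) If $R\ge2$, and $V\ge M_0$ and $f=g=0$ on $[\Sigma]_R$, then*
$$\mathcal T^U_V(f,g)\le\mathcal T^{U\setminus\Sigma}_V(f,g)+CH^2e^{-R/3}|[\Sigma]_1|.$$

*(b) In general, $\mathcal T^U_V(f,g)\le\mathcal T^{U\setminus\Sigma}_V(f,g)+CH^2|[\Sigma]_2|$.*

*Proof.* (a) Let $d(s)=(1+s)^{-1/8}$. Starting from $V$, increase the mass at rate $\dot V_s=\mathbf 1_{[\Sigma]_{d(s)}}$ for $s\in[0,\infty)$.

Let $x\in[\Sigma]_{d(s)}$. Lemma 4.3 with radius $R-1$ gives $u_s(x)\le CHe^{-R/2}$. For $s\ge2M_0$ we also have $V_s\ge s/2$ on $[\Sigma]_{d(s/2)}$, which contains a ball of radius $cs^{-1/8}$ about $x$. The same lemma then gives $u_s(x)\le CHs^{-3/4}$. By Lemma 4.1(1), the total decrease of $\mathcal T$ is at most
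$$CH^2|[\Sigma]_1|\int_0^\infty\min(e^{-R},s^{-3/2})\,ds\le CH^2e^{-R/3}|[\Sigma]_1|.$$
In the limit the field vanishes on $\Sigma$, and the mass elsewhere is at least $V$. Monotonicity gives (a).

(b) Add $M_0$ to the mass on $[\Sigma]_2$ and delete the fields there. By (2.5) and Lemma 4.1, this lowers $\mathcal T$ by at most $CH^2|[\Sigma]_2|$. Apply (a), and then restore the mass and the fields by monotonicity. ∎

*Proof of Proposition 2.1.* Note that $\log\langle e^{h\phi(1)}\rangle^U=\mathcal T^U(h/2,h/2)$. Let $D$ have sides at least $L$. Pack $\mathbb T_N$ with integer translates of $D$ separated by gaps of width between $1$ and $2$, and let $\Sigma$ be the remainder. For bounded $h\ge0$, Proposition 4.4(b) and monotonicity give
$$\Big|N^{-3}\log\langle e^{h\phi(1)}\rangle-|D|^{-1}\log\langle e^{h\phi(1)}\rangle^D\Big|\le C/L+C_D/N.$$
So the sequence in (1.1) is Cauchy, and Dirichlet boxes have the same limit.

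By the Lee–Yang theorem, the finite volume magnetisations are analytic on $\{\operatorname{Re}h>0\}$ with non-negative real part. They are bounded at $h=1$, so they form a normal family. Every limit point equals $\partial_hP$ on $(0,\infty)$, which proves the remaining claims. ∎

## 5 Long-range order in Dirichlet boxes

We compare a box in zero field with the same box in a small field. Lemma 5.1 will let us choose the field so that the magnetisation is close to $m_*$, while $\langle\phi_x^2\rangle$ hardly changes. Lemma 5.2 then shows that the whole two-point function hardly changes.

### 5.1 An application of the Lee–Yang theorem

The following argument, saturation followed by analytic continuation, is in the spirit of the treatment of boundary fields in [MMP84].

**Lemma 5.1.** *For every $s>0$, $m(r+\delta,s\delta)\to m_*$ as $\delta\downarrow0$.*

*Proof.* By Lemma 4.1(3) and (2.5), $m(r+\delta,h+A\delta)\ge m(r,h)$ if $h>0$ and $h+A\delta\le1$. Hence, for $s>A$ and small $\delta$,
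$$m_*\le m(r+\delta,s\delta)\le m(r,s\delta)\longrightarrow m_*.$$
The functions $s\mapsto m(r+\delta,s\delta)$ are analytic on the right half-plane, with non-negative real part. By Vitali's theorem, they converge to $m_*$ on the whole half-plane. ∎

### 5.2 The energy determines the two-point function

On a fixed lattice, a statement of the following kind goes back to Lebowitz [L77]. The point here is uniformity in $\varepsilon$.

**Lemma 5.2.** *Given $\ell\ge1$ and $\eta>0$, there exist $R,\kappa>0$ such that the following holds for small $\varepsilon$. Let $b$ be an axis-parallel cube with side in $[\ell,2\ell]$. Let $B=[b]_R\subset U$, $w\in[0,1]$ and $h\in[0,\kappa]$. Then*
$$\int_B\big(\langle\phi_x^2\rangle^U_{w,h}-\langle\phi_x^2\rangle^U_{w,0}\big)dx\le\kappa\quad\Longrightarrow\quad\langle X_b^2\rangle^U_{w,h}-\langle X_b^2\rangle^U_{w,0}\le\eta.$$

*Proof.* Constants may depend on $\ell$. Let $W=\frac12(M_0-w)\int_B\phi^2$, and tilt both measures by $e^{-sW}$, $s\in[0,1]$. Let $S_s$ and $S_s'$ denote, in this proof, their two-point functions in field $h$ and $0$ respectively. Thus $0\le S_s'\le S_s$. We show that $S_s'/S_s$ is almost constant in $s$, and close to $1$ at $s=1$.

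*Step 1: a lower bound.* We have $S_s\ge\underline S:=\langle\phi_y\phi_z\rangle^B_{M_0,0}$. We claim that for each $\eta'>0$ there is $c_0>0$ such that, for all large $R$, the set $G=\{(y,z)\in b\times b:\underline S\ge c_0\}$ misses at most measure $\eta'$ of $b\times b$.

The two-point function of the measure $\mu$ in (I4) is strictly positive, by the Källén–Lehmann representation. The torus two-point functions at mass $r+M_0$ converge to it in $L^2_{\rm loc}$. Indeed, they converge as distributions, and their Fourier transforms are bounded by $C\min(1,|k|^{-2})$.

It remains to compare the torus with $B$. Each moment of $\phi(\mathbf 1_b)$ is increasing in the domain, so
$$\tfrac12\iint_{b\times b}\big(\langle\phi_y\phi_z\rangle_{M_0,0}-\underline S\big)\le\langle e^{\phi(\mathbf 1_b)}\rangle_{M_0,0}-\langle e^{\phi(\mathbf 1_b)}\rangle^B_{M_0,0}\le CR^2e^{-R/3}.$$
The last step is Proposition 4.4(a), with $f=g=\frac12\mathbf 1_b$ and $\Sigma$ a unit shell along $\partial B$. The integrand is non-negative, so the claim follows.

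*Step 2: the ratio is almost constant.* Let $\mathbb E_s$ be the product of the two tilted measures, with fields $\phi$ and $\phi'$. Put
$$t=(\phi+\phi')/\sqrt2,\qquad q=(\phi-\phi')/\sqrt2,\qquad\mathcal G=\sigma(|t|,|q|).$$
Given $\mathcal G$, the signs of $t$ and $q$ are independent Ising ferromagnets in non-negative fields. Hence
$$O:=W(\phi)-W(\phi')=(M_0-w)\int_Btq\qquad\text{satisfies}\qquad\bar O:=\mathbb E_0[O\mid\mathcal G]\ge0.$$
By the hypothesis, $\|\bar O\|_1=\mathbb E_0O\le M_0\kappa$. By (2.6) and (2.7), $\|\bar O\|_2\le C_R$. Interpolation gives $\|\bar O\|_{4/3}\le C_R\sqrt\kappa$.

For a function $|e|\le1$ on $b\times b$, let $\Xi=\iint e(y,z)\phi_y\phi_y'\phi_z\phi_z'$. Differentiating in $s$ gives
$$\iint e\,(S_s'\partial_sS_s-S_s\partial_sS_s')=-\operatorname{Cov}_s(O,\Xi).$$
Since $2\phi\phi'=t^2-q^2$ and $\phi^2+\phi'^2=t^2+q^2$, both $\Xi$ and the density $\rho_s$ of $\mathbb E_s$ with respect to $\mathbb E_0$ are $\mathcal G$-measurable. Therefore
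$$\operatorname{Cov}_s(O,\Xi)=\mathbb E_0\big[\bar O\,\rho_s\,(\Xi-\mathbb E_s\Xi)\big].$$
By (2.7), $\|\rho_s\|_8\le C_R$. The Gaussian inequality, Cauchy–Schwarz and (2.6) give $\mathbb E_s\Xi^8\le C\|S_s\|_{L^2(b\times b)}^{16}\le C$. By Hölder's inequality, the covariance is at most $C_R\sqrt\kappa$ in absolute value. Optimising over $e$, we get
$$\iint_G\big|\partial_s(S_s'/S_s)\big|\le C_Rc_0^{-2}\sqrt\kappa.\tag{5.1}$$

*Step 3: conclusion.* At $s=1$ the additional mass on $B$ is $M_0$. Split the field $h$ into its parts outside and inside $B$. Lemma 4.3, (2.2) and (2.6) bound the magnetisation on $b$ by $Ce^{-R/2}+C_R\kappa$. By (2.1), $S_1-S_1'$ is at most the square of this on $b\times b$. With (5.1),
$$\iint_G(1-S_0'/S_0)\le\epsilon_1:=c_0^{-1}(Ce^{-R/2}+C_R\kappa)^2+C_Rc_0^{-2}\sqrt\kappa.$$
Cauchy–Schwarz on $G$ and on its complement now gives
$$\iint_{b\times b}(S_0-S_0')\le\big(\sqrt{\epsilon_1}+\sqrt{\eta'}\big)\|S_0\|_{L^2(b\times b)}.$$
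The last norm is bounded independently of $R$. Choose $\eta'$ small, then $R$ large, then $\kappa$ small. ∎

### 5.3 Proofs of Proposition 3.2 and Corollary 1.3

*Proof of Proposition 3.2.* By monotonicity in the domain and Lemma 3.3, $\langle X_b^4\rangle^D\le m_*^4+o(1)$ as $\ell\to\infty$. It therefore suffices to show, for any fixed $\ell$ and $\eta$, that for large $k$ and small $\varepsilon$,
$$\operatorname*{avg}_{b\subset D}\langle X_b^2\rangle^D\ge m_*^2-4\eta.\tag{5.2}$$

Take $R,\kappa$ from Lemma 5.2. Let $s>0$ be small, to be fixed below. By Lemma 5.1, choose $\delta\le1$ such that $h=s\delta\le\min(\kappa,1)$ and $m(r+\delta,h)^2\ge m_*^2-\eta$.

The function $w\mapsto\log\langle e^{h\phi(1)}\rangle^D_{w,0}$ takes values in $[0,Ah|D|]$. By the mean value theorem, some $w\in[0,\delta]$ satisfies
$$\int_D\big(\langle\phi_x^2\rangle^D_{w,h}-\langle\phi_x^2\rangle^D_{w,0}\big)dx\le2As|D|.$$
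The integrand is non-negative. So the hypotheses of Lemma 5.2 hold for all but a fraction $C_{\ell,R}(s/\kappa+1/k)$ of the blocks. Fix $s$ so that this fraction is at most $\eta/A^2$ for large $k$.

For the remaining blocks, the lemma and monotonicity in the mass give $\langle X_b^2\rangle^D\ge(\langle X_b\rangle^D_{\delta,h})^2-\eta$. Using (2.5) on the exceptional blocks, and then Jensen's inequality,
$$\operatorname*{avg}_{b\subset D}\langle X_b^2\rangle^D\ge\big(\langle X_D\rangle^D_{\delta,h}\big)^2-2\eta.$$
Proposition 2.1 now gives (5.2). ∎

*Proof of Corollary 1.3.* By Lemma 4.1(1), $P(r,h)$ is continuous in $r$. So $m_*=\inf_{h>0}P(r,h)/h$ is upper semicontinuous. It is also non-increasing, and hence left-continuous.

For right-continuity, fix $D$ satisfying (5.2). By (2.6) and the Gaussian inequality, raising $r$ by $\delta$ lowers the left side of (5.2) by at most $C_D\delta$. On the other hand, monotonicity and Gaussian domination give
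$$\langle X_b^2\rangle^D_{\delta,0}\le\langle\mathfrak m_N^2\rangle_{\delta,0}+C/\ell.$$
Let $N\to\infty$ and apply Lemma 3.3 to the whole torus. We obtain
$$m_*(r)^2\le m_*(r+\delta)^2+C/\ell+4\eta+C_D\delta.$$
Let $\delta\to0$, and then $\eta\to0$ and $\ell\to\infty$. ∎

## 6 Surface tension

### 6.1 Definition and isotropy

For an oriented cube $Q$ of side $L$, let $\mathcal T_Q$ be the functional $\mathcal T^U_V$ with $U=[Q]_{\sqrt L}$ and $V=M_0\mathbf 1_{Q^c}$. Let $f_Q^\pm=\frac KL\mathbf 1_{Q^\pm}$.

**Lemma 6.1.** *For large $L$ and $0<K\le L$, there are uniformly bounded numbers $\tau(L,K)$ with the following property. Whatever the position of $Q$, all limit points of $\mathcal T_Q(f_Q^+,f_Q^-)$ as $\varepsilon\to0$ lie in $[L^2\tau(L,K)-1,\ L^2\tau(L,K)]$.*

*Proof.* Consider $\mathcal T^{\mathbb T_N}_V(f_Q^+,f_Q^-)$ with the same $V$. It is determined by the law, at constant mass $r+M_0$, of $\phi(\mathbf 1_{Q^+})$, $\phi(\mathbf 1_{Q^-})$ and the centred variable $\int_Q(\phi^2-\langle\phi^2\rangle)$. These three variables have uniformly bounded exponential moments, by (2.5) and (2.7).

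By (2.7), we can replace $\mathbf 1_Q$ in the third variable by a radial mollification of it, with uniformly small error in $L^2$. By (I5), we can then mollify $\phi$, with an error that is small in probability after subtracting a constant. The centring fixes that constant. By (I4), the joint law therefore converges as $\varepsilon\to0$ and $N\to\infty$. Since $\mu$ is Euclidean invariant, the limit does not depend on the position of $Q$. Define
$$L^2\tau(L,K)=\lim_N\lim_\varepsilon\mathcal T_V^{\mathbb T_N}(f_Q^+,f_Q^-).$$

Apply Proposition 4.4(a) to a unit shell around $U$. This gives $0\le\mathcal T^{\mathbb T_N}_V-\mathcal T_Q\le CL^2e^{-\sqrt L/3}\le1$.

For boundedness, apply Proposition 4.4(b) to $\Sigma=[\partial Q^+]_1$. Each remaining component sees only one of the two fields, so $\tau(L,K)\le C$. ∎

The surface tension is
$$\tau=\sup_{K>0}\ \liminf_{L\to\infty}\tau(L,K)<\infty.$$

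*Proof of Proposition 3.6(a).* Choose $K$ with $\liminf_L\tau(L,K)>\tau'$. The cubes $Q_i=N\Delta_i$ have sides $L_i=N\rho_i$, and the fields associated with $\psi^\pm$ are $\sum_if_{Q_i}^\pm$. For large $N$, the sets $[Q_i]_{\sqrt{L_i}}$ are separated. Restricting the domain to them and raising the mass outside the cubes both lower $\mathcal T$. Hence
$$N^2\Theta_N(\psi^+,\psi^-)\ge\sum_i\big(L_i^2\tau(L_i,K)-1\big),$$
which gives the claim. ∎

### 6.2 Proof of Proposition 3.6(b)

Let $H=e^{AM_0}$ and fix $\delta\in(0,\frac12)$. Choose, in this order:

- $R$ with $e^{-R/3}\le\delta$;
- $K\ge4HR/\delta^2$;
- a large $L\ge K$ with $\tau(L,K)\le\tau+\delta$;
- $N$ large, and in particular such that $K'/N\le K/L$.

Constants below may depend on $E$, but not on these parameters. Write $\Omega=NE$.

On each face of $\Omega$, place oriented cubes $Q_j$ of side $L$ along a square grid of period $L+4\sqrt L$. Their plus halves lie in $\Omega$ and their minus halves in $\Omega^c$. Keep only those at distance at least $2L$ from the other faces. There are at most $\operatorname{Per}(E)N^2/L^2$ such cubes.

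Let $Q_j(a)$ be the concentric cube of side $a$. The cubes $Q_j((1-\delta)L)$ cover all of $\partial\Omega$ except an area $C\delta N^2$.

*Step 1: layers on which a strong field is cheap.* This step plays the role of the minimal section argument of [B99]. Let $J=\lfloor\delta L/(2R)\rfloor$ and $a_i=(1-\delta)L+2Ri$. The $J$ layers $Q_j(a_i+2R)^+\setminus Q_j(a_i)^+$, $0\le i<J$, are disjoint subsets of $Q_j^+$.

By Lemma 4.1(2), $\int_{Q_j^+}\partial_f\mathcal T_{Q_j}\le\frac LK\mathcal T_{Q_j}$ at $(f^+_{Q_j},f^-_{Q_j})$. By the same lemma, there is a layer on which adding $H$ to $f$ multiplies $\mathcal T_{Q_j}$ by at most $1+HL/(KJ)\le1+\delta$. Repeat the argument for $g$.

We obtain half-cubes $P_j^\pm=Q_j(a_j^\pm)^\pm$ and layers $\mathcal L_j^\pm=Q_j(a_j^\pm+2R)^\pm\setminus P_j^\pm$ such that, for small $\varepsilon$,
$$\mathcal T_{Q_j}\big(f^+_{Q_j}+H\mathbf 1_{\mathcal L_j^+},\ f^-_{Q_j}+H\mathbf 1_{\mathcal L_j^-}\big)\le(1+\delta)^2(\tau+2\delta)L^2.\tag{6.1}$$

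*Step 2: making the exterior massive.* Start on $\mathbb T_N$ from $V=0$, $f=\frac{K'}N\mathbf 1_\Omega$ and $g=\frac{K'}N\mathbf 1_{\Omega^c}$. Let $\mathcal W$ be the complement of $\bigcup_j(P_j^+\cup P_j^-)$.

For $s\in[0,M_0]$, put $V=s\mathbf 1_{\mathcal W}$, and add $e^{As}-1$ to $f$ on $\mathcal W\cap\Omega$ and to $g$ on $\mathcal W\setminus\Omega$. By (2.5), $u\le Ae^{As}$. So $\mathcal T$ does not decrease, by Lemma 4.1(3). At the end, $V=M_0$ on $\mathcal W$ and $f,g\le H$.

*Step 3: deleting the exterior fields.* Delete $f$ on $\mathcal Z=\Omega\setminus\bigcup_j(P_j^+\cup\mathcal L_j^+)$. For $x\in\mathcal Z$, let $d(x)$ be the distance to $\Omega^c\cup\bigcup_jP_j^+$. On the ball of radius $d(x)$ about $x$, we have $g=0$ and $V=M_0$. By Lemma 4.1(2), Lemma 4.3 and (2.5), $\mathcal T$ decreases by at most
$$2H\int_{\mathcal Z}\langle\phi_x\rangle_{V,g}\,dx\le C\int_{\mathcal Z}e^{-\operatorname{dist}(x,\partial\Omega)/2}dx+C\sum_j\int_{\mathcal Z}e^{-\operatorname{dist}(x,P_j^+)/2}dx.$$

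In the first integral, either the point of $\partial\Omega$ nearest to $x$ is uncovered, or $\operatorname{dist}(x,\partial\Omega)\ge L/4$. So this integral is at most $C(\delta+e^{-L/8})N^2$.

In the second, every $x\in\mathcal Z$ is at distance at least $R$ from each $P_j^+$. So each term is at most $CL^2e^{-R/3}$.

The total loss is at most $C\delta N^2$. Delete $g$ outside $\bigcup_j(P_j^-\cup\mathcal L_j^-)$ in the same way.

*Step 4: separating the cubes.* The remaining fields are supported in $\bigcup_jQ_j$ and are bounded by those in (6.1). The mass is $M_0$ outside $\bigcup_jQ_j$. Apply Proposition 4.4(a) to unit shells around the sets $[Q_j]_{\sqrt L}$, at a cost $CN^2e^{-\sqrt L/3}$. By additivity, monotonicity and (6.1),
$$\Theta_N(K'\mathbf 1_E,K'\mathbf 1_{E^c})\le(1+\delta)^2(\tau+2\delta)\operatorname{Per}(E)+C\delta.$$
Let $N\to\infty$ and then $\delta\to0$. ∎

## 7 Low temperatures

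*Proof of Theorem 1.2.* Here constants are independent of $\beta$, and $N\in4\mathbb N$ is large depending on $\beta$. All cubes are unit cubes. By Remark 2.2, (2.4) holds under $\nu_N$ with $2$ in place of $4$.

**The magnetisation.** By (2.4) and Jensen's inequality, $\mathbb E|X_Q|\ge\sqrt\beta-C$. Gaussian domination gives $\mathbb E(X_Q-\mathfrak m_N)^2\le C$. So $\mathbb E|\mathfrak m_N|\ge\sqrt\beta-C$, and Lemma 3.3 gives $m_*\ge\sqrt\beta-C$.

Also $P(r,2)\le2\sqrt\beta+C$ by (2.4), and $P(r,1)\ge m_*$. Hence
$$m_*\le m(r,1)\le P(r,2)-P(r,1)\le\sqrt\beta+C.$$

**The upper bound on $\tau$.** By concavity, $m(r,\sqrt\beta)\le m_*+\sqrt\beta\,(m(r,1)-m_*)\le C\sqrt\beta$. So (2.5) holds for $H\ge\sqrt\beta$ with $A$ independent of $\beta$.

For such $H$, the proofs of Lemma 4.3 and Proposition 4.4 use only this bound and (I3). Their constants are therefore independent of $\beta$. Let $E$ be a slab filling half of $\mathbb T$, and apply Proposition 4.4(b) with $H=\sqrt\beta$ and $\Sigma=[\partial(NE)]_1$. This gives $\limsup_N\Theta_N(K'\mathbf 1_E,K'\mathbf 1_{E^c})\le C\beta$ for every $K'$. By (3.4), $2\tau\le C\beta$.

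**The lower bound on $\tau$.** We first show that
$$\langle\phi_0^2\rangle_{1,0}\ge G_\varepsilon(0)+c\beta.\tag{7.1}$$
Write $m_*(\lambda,r)$ to display the parameters. Scaling by a factor $2$ and monotonicity in the mass give
$$m_*(4/\beta,r_\beta+1)=2^{-1/2}m_*\big(8/\beta,-12+o(1)\big)\ge2^{-1/2}m_*(8/\beta,r_{\beta/2})\ge\sqrt\beta/3.$$
By Theorem 1.1, $\langle|\mathfrak m_N|\rangle_{1,0}\ge\sqrt\beta/4$.

Let $\pi$ be the lattice measure at mass $r_\beta+1$, and $\pi'$ the one at the mass $r'$ of (I3). The susceptibility of $\pi'$ is bounded, so the Gaussian inequality gives $\pi'(e^{hN^3|\mathfrak m_N|})\le2e^{Ch^2N^3}$. The entropy inequality with $h=c\sqrt\beta$ yields $\operatorname{Ent}(\pi|\pi')\ge c\beta N^3$. On the other hand,
$$\operatorname{Ent}(\pi|\pi')+\operatorname{Ent}(\pi'|\pi)=\tfrac12(r'-r_\beta-1)N^3\big(\pi(\phi_0^2)-\pi'(\phi_0^2)\big),$$
and $\pi'(\phi_0^2)\ge G_\varepsilon(0)-C$ by (I3). This proves (7.1).

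Next we improve the contour bounds of [CGW22], splitting $X_Q^2$ as in [GJS75]. Let $\mathcal A$ be a union of $j$ cubes. Let $\Pi$ project onto functions supported in $\mathcal A$ with mean zero on each cube, so that
$$\sum_{Q\subset\mathcal A}X_Q^2=\int_{\mathcal A}\phi^2-\|\Pi\phi\|_2^2.$$
The operator $T=\Pi(-\Delta)^{-1}\Pi$ is bounded by the direct sum of the Neumann Green operators of the cubes. Hence $T\le\frac12$ and $\operatorname{tr}T^2\le Cj$. Since $\Pi\le\mathbf 1_{\mathcal A}$, we also have $\operatorname{tr}T\le j(G_\varepsilon(0)+C)$.

By Griffiths' inequality, $\log\langle e^{-\frac12\int_{\mathcal A}\phi^2}\rangle\le-\frac j2\langle\phi_0^2\rangle_{1,0}$. Cauchy–Schwarz, (2.3) and (7.1) now give
$$\Big\langle\exp\Big(-\tfrac14\sum_{Q\subset\mathcal A}X_Q^2\Big)\Big\rangle\le e^{-c\beta j}.$$
So for a small fixed $\alpha>0$, all $j$ cubes satisfy $|X_Q|<\alpha\sqrt\beta$ with probability at most $e^{-c\beta j}$.

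By Gaussian domination, $j$ disjoint pairs of neighbours all satisfy $|X_Q-X_{Q'}|>\alpha\sqrt\beta$ with probability at most $(2e^{-c\beta})^j$. Any face between opposite signs falls under one of these two cases. Thus $\sigma_Q=\operatorname{sgn}X_Q$ satisfies the hypothesis of Lemma 3.4 with $n=N$ and $p=e^{-c\beta}$.

Apply that lemma with $\eta=\frac18$ and $\Delta=\mathbb T$. By (2.4), $\operatorname{avg}_Q|X_Q-\sqrt\beta\sigma_Q|\le C$ outside a negligible event. So, up to negligible events, $|\mathfrak m_N|<m_*/8$ implies $|E|\in[\frac14,\frac34]$, and hence $\operatorname{Per}(E)\ge c$. This has probability at most $2e^{-c\beta N^2}$. Comparing with (1.3) and using $I\le2$, we get $\tau\ge c\beta$. ∎

## 8 Decay of the spectral gap

*Proof of Corollary 1.4.* We use the test function of [CGW22, Section 7]. Insert into the Poincaré inequality a smooth odd function of $\mathfrak m_N$ that equals $\pm1$ when $\pm\mathfrak m_N\ge\zeta m_*$. This gives
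$$\mathrm{gap}_{\beta,N}\le\frac{C_\zeta}{N^3}\,\frac{\nu_{\beta,N}(|\mathfrak m_N|<\zeta m_*)}{1-\nu_{\beta,N}(|\mathfrak m_N|<\zeta m_*)}.$$
Apply (1.3), let $\zeta\to0$, and use $I(1/2)=2$. ∎
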